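\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks]{hyperref}

\algnewcommand{\Input}{\item[\textbf{Input:}]}
\algnewcommand{\Output}{\item[\textbf{Output:}]}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\K}{\mathbb{K}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\caO}{\mathcal{O}}
\newcommand{\blowup}[2]{{#1}^{\{#2\}}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ncrank}{nc-rank}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\val}{val}

\title{Non-commutative Rank via Blow-ups of Small Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
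\maketitle

\begin{abstract}
The non-commutative rank (nc-rank) of an $n\times n$ linear matrix equals the normalized rank of its $d$th-order blow-up once $d\ge n-1$.
Oki and Soma showed that $d=2$ is enough for the matrices of linear matroid parity.
We study blow-ups of small order for arbitrary linear matrices.
First, we determine their exact approximation ratio: over every field, the normalized rank of the $d$th-order blow-up is at least $1-\binom{2d}{d}4^{-d}$ times the nc-rank, and this constant is best possible for every $d$.
The proof gives a greedy algorithm that computes the nc-rank and an optimal dual solution in deterministic polynomial time.
Second, we show that whenever the rank is smaller than the nc-rank, a blow-up of order $O(n^{2/3})$ already increases the normalized rank.
Consequently, every algebraic branching program computing a nonzero polynomial identity of $d\times d$ matrices has size $\Omega(d^{3/2})$.
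This improves the linear bound given by the Amitsur--Levitzki theorem for a problem of Bogdanov and Wee.
\end{abstract}

\section{Introduction}\label{sec:introduction}

Many combinatorial optimization problems can be encoded by a \emph{linear matrix}
\begin{equation}\label{eq:linear}
    A=\sum_{i=1}^m x_iA_i,
\end{equation}
where the $x_i$ are indeterminates and the $A_i$ are matrices over a field $\K$.
Matching, linear matroid intersection, and linear matroid parity all amount to computing $\rank A$ over $\K(x_1,\dots,x_m)$ for suitable coefficients~\cite{Edmonds,Lovasz}.
No deterministic polynomial-time algorithm is known for general coefficients.
The \emph{non-commutative rank} (nc-rank), in which the $x_i$ do not commute, is an upper bound on the rank that can be computed in deterministic polynomial time~\cite{GGOW,IQS2,HH}.

The two ranks are connected by \emph{blow-ups}.
Replacing each $x_i$ with a $d\times d$ matrix $X_i$ of new indeterminates gives the $d$th-order blow-up $\blowup{A}{d}=\sum_i X_i\otimes A_i$.
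Its normalized rank $\frac1d\rank\blowup{A}{d}$ lies between $\rank A$ and $\ncrank A$, and it can be evaluated by random substitution at a cost that grows with $d$.
Oki and Soma~\cite{OS} proved that, for rank-two skew-symmetric coefficients, the nc-rank is twice the optimum of fractional linear matroid parity and is attained at $d=2$.
The speed of their algorithms rests on this order being constant.
Iwamasa~\cite{Iwamasa} recently extended the result by bounding the required order in terms of the ranks of the coefficients.

For an arbitrary $n\times n$ linear matrix, the two ends of the range are well understood.
At $d=1$, we have $\rank A\ge\frac12\ncrank A$~\cite{FR}, and the factor $\frac12$ is optimal~\cite{DM2}.
For $d\ge n-1$, the normalized rank is equal to the nc-rank~\cite{DM1}.
This paper concerns the range in between:
\emph{How much of the nc-rank does a blow-up of order $d\ll n$ capture?}

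\subsection{Contributions}
We answer this question exactly in terms of the approximation ratio, and we give a sublinear bound on the order needed to improve on the commutative rank.

\subsubsection{Approximation Ratio of Every Blow-up}
Let $\gamma_d=\binom{2d}{d}4^{-d}$.
It is standard that $\gamma_d<1/\sqrt{\pi d}$ and that the two sides are asymptotically equal.
We show that, for every field and every $d\ge1$,
\begin{equation}\label{eq:ratio}
    \inf_{A\ne O}\frac{\rank\blowup{A}{d}}{d\cdot\ncrank A}=1-\gamma_d
\end{equation}
(Theorem~\ref{thm:ratio}).
The first values are $\frac12,\frac58,\frac{11}{16},\frac{93}{128}$.
Thus order $\Theta(\varepsilon^{-2})$ is necessary and sufficient to obtain a $(1-\varepsilon)$-fraction of the nc-rank of every linear matrix.
In particular, no bound of the form $1-O(1/d)$ holds.

The proof uses rectangular blow-ups, for which we also find the exact constant.
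Its key step is that the ranks contributed by the last block row and the last block column add up to at least the nc-rank.
This gives the recurrence of a fair coin-tossing game.
Multiplication in an exterior algebra shows that the resulting bound is tight.

\subsubsection{Greedy Algorithm for Nc-rank}
The key step only requires that the rank cannot be increased by changing the bottom-right block.
We can therefore fill in the blocks one at a time, without revisiting any of them.
The resulting algorithm computes the nc-rank together with primal and dual certificates (Theorem~\ref{thm:greedy}).
It uses only Gaussian elimination, and over $\Q$ it substitutes only small integers.
It is polynomial but is not meant to compete in speed; its merit is that the analysis takes a few lines.

\subsubsection{Sublinear Blow-ups and Identities of Matrix Algebras}
Suppose that $r=\rank A<\ncrank A$.
The known augmentation step~\cite{IQS1} increases the normalized rank with a blow-up whose order can be linear in $r$.
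We prove that
\[
    \tfrac1d\rank\blowup{A}{d}\ge r+1
    \qquad\text{for every } d\ge\bigl(\tfrac32(r+1)\bigr)^{2/3}
\]
(Theorem~\ref{thm:sublinear}).
Hence order $O(n^{2/3})$ decides whether the rank equals the nc-rank, and it attains the nc-rank whenever the two differ by one.

The latter case contains identity testing for non-commutative formulas and algebraic branching programs (ABPs).
Bogdanov and Wee~\cite{BW} asked how large an ABP must be in order to compute a nonzero polynomial that vanishes on all $d\times d$ matrices, and the answer is conjectured to be exponential in $d$.
Such a polynomial has degree at least $2d$~\cite{AL}, which gives a linear lower bound.
We know of no earlier superlinear bound for general ABPs.
We prove the bound $\frac23d^{3/2}-1$, and it extends to rational functions that are regular at a scalar point (Corollary~\ref{cor:abp}).

\subsection{Related Work and Future Directions}

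\paragraph{Ranks of blow-ups.}
Convergence of the normalized ranks can be seen as a case of Crawley-Boevey's theorem on general representations of quivers~\cite{CB}.
Ivanyos, Qiao, and Subrahmanyam~\cite{IQS1} proved that $\rank\blowup{A}{d}$ is divisible by $d$.
Derksen and Makam~\cite{DM1} introduced the concavity argument for rectangular blow-ups that yields the order $n-1$.
Our inequality is a different relation among the same ranks.
For $d=1$, it reduces to the argument of Flanders~\cite{Flanders} and Fortin and Reutenauer~\cite{FR}.
Exterior multiplication is a classical source of singular matrix spaces~\cite{EH}; its blow-ups are the Koszul flattenings of~\cite{LO}, and it was used in~\cite{DM2} for the case $d=1$ of~\eqref{eq:ratio}.
Hirai~\cite{Hirai} studies a hierarchy of polytopes defined by blow-ups.

\paragraph{Algorithms.}
The algorithms of~\cite{GGOW,IQS2,HH} are based on operator scaling, Wong sequences, and convex optimization on CAT(0) spaces, respectively.
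Chatterjee et al.~\cite{CGGRT} recently placed bipartite matching in NC; see also~\cite{KS}.
Our algorithm is closer to the local search methods for the commutative rank due to Geelen~\cite{Geelen} and Bl\"aser, Jindal, and Pandey~\cite{BJP}.

\paragraph{Polynomial identities.}
Arvind et al.~\cite{AJMR} proved that an identity of $d\times d$ matrices has exponentially many monomials.
This does not bound ABP size, since small ABPs can compute exponentially many monomials.
Recent works~\cite{OpenAI,Bhardwaj} construct explicit matrices of polynomial dimension that detect all small formulas or ABPs, whereas our question is how small generic matrices can be.
Our proof uses a flag of subspaces that resembles the Wong sequence~\cite{IKQS}, except that the order of the blow-up grows along the flag.
The use of block triangular substitutions is classical in the theory of polynomial identities~\cite{Lewin}.

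\paragraph{What remains open.}
We do not determine the least order that attains the nc-rank of \emph{every} $n\times n$ linear matrix.
The known bounds remain $\lfloor\sqrt{n+1}\rfloor$ and $n-1$~\cite{DM1}.
Our sublinear bound covers the first increase of the normalized rank, and the proof does not iterate.
The conjectured exponential lower bound for ABPs also remains open.

\subsection{Organization}
Section~\ref{sec:preliminaries} fixes notation and states the results we use.
Section~\ref{sec:ratio} determines the approximation ratio, and Section~\ref{sec:greedy} turns its proof into an algorithm.
Section~\ref{sec:sublinear} proves the sublinear bound and applies it to polynomial identities.

\section{Preliminaries}\label{sec:preliminaries}

We write $[n]=\{1,\dots,n\}$, and $U\le E$ means that $U$ is a subspace of $E$.
A linear matrix~\eqref{eq:linear} need not be square.
We view its coefficients as linear maps $A_i\colon E\to F$ between finite-dimensional spaces and put $A(U)=\sum_i A_iU$ for $U\le E$.

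For a tuple $X=(X_1,\dots,X_m)$ of $q\times p$ matrices over $\K$, let
\[
    A[X]=\sum_{i=1}^m X_i\otimes A_i\colon E^p\to F^q .
\]
This matrix has $q$ block rows and $p$ block columns, and its $(a,b)$ block is $\sum_i(X_i)_{ab}A_i$.
We call $v_1,\dots,v_p\in E$ the \emph{components} of $v=(v_1,\dots,v_p)\in E^p$.
Let $\rho_A(p,q)$ be the rank of $A[X]$ when the entries of $X$ are distinct indeterminates.
Thus $\rho_A(d,d)=\rank\blowup{A}{d}$ and $\rho_A(p,0)=\rho_A(0,q)=0$.

\subsection{Non-commutative Rank}
The nc-rank of $A$ is its rank over the free skew field generated by $x_1,\dots,x_m$~\cite{Cohn}.
For $U\le E$, define
\[
    \val_A(U)=\dim E-\dim U+\dim A(U).
\]

\begin{theorem}[\cite{FR}]\label{thm:FR}
Every linear matrix satisfies $\ncrank A=\min_{U\le E}\val_A(U)$.
\end{theorem}

If $X$ is a tuple of $d\times d$ matrices, then $A[X]$ maps $U^d$ into $A(U)^d$, so $\rank A[X]\le d\val_A(U)$.
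Together with block diagonal substitutions, this gives
\begin{equation}\label{eq:sandwich}
    d\rank A\le\rank\blowup{A}{d}\le d\ncrank A .
\end{equation}

\begin{theorem}[\cite{IQS1,DM1,DM2}]\label{thm:DM}
Let $A$ be a linear matrix and $d\ge1$.
\begin{enumerate}
\item[\textup{(1)}] The number $\rank\blowup{A}{d}$ is divisible by $d$.
\item[\textup{(2)}] If $d\ge\ncrank A-1$, then $\rank\blowup{A}{d}=d\ncrank A$.
\end{enumerate}
\end{theorem}

Part (2) is usually stated for square matrices of full nc-rank.
The version above follows by applying that statement to a largest submatrix that is invertible over the free skew field.

The numbers $\rho_A(p,q)$ do not change under field extension, and by Theorem~\ref{thm:DM} neither does $\ncrank A$.
In the proofs of Sections~\ref{sec:ratio} and~\ref{sec:sublinear}, we therefore assume that $\K$ is algebraically closed.
Then $\rank A[X]=\rho_A(p,q)$ on a nonempty Zariski open set of tuples $X$.
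Finitely many nonempty open sets always have a common point.

\subsection{Linear Algebra Toolbox}

\begin{lemma}\label{lem:first-order}
Let $M$ and $N$ be matrices of the same size, and let $R\subseteq\K\setminus\{0\}$ satisfy $|R|\ge\rank N$.
If $\rank(M+\lambda N)\le\rank M$ for all $\lambda\in R$, then $N(\ker M)\le\im M$.
\end{lemma}

\begin{proof}
Change bases so that $M=\left[\begin{smallmatrix}I_s&O\\O&O\end{smallmatrix}\right]$.
If the conclusion fails, the bottom-right block of $N$ has a nonzero entry $c$.
Bordering the first $s$ rows and columns with the row and column of $c$ gives a minor of $M+\lambda N$ of the form $c\lambda+O(\lambda^2)$.
This nonzero polynomial has degree at most $\rank N$ and vanishes at $0$.
It therefore cannot vanish on all of $R$, a contradiction.
\end{proof}

We also use leading monomials in the exterior algebra $\Lambda$ of $\K^m$.
An ordered basis of $\K^m$ gives a monomial basis of $\Lambda$ indexed by subsets.
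Write $S\succ S'$ if the first element of the symmetric difference of $S$ and $S'$ belongs to $S$.
The \emph{leading monomial} of a nonzero $f\in\Lambda$ is the largest subset occurring in $f$.
Two facts are immediate.
\begin{itemize}
\item The dimension of a subspace of $\Lambda$ is the number of distinct leading monomials of its elements.
\item If $f$ has leading monomial $S$ and $G$ is disjoint from $S$, then multiplying $f$ by the monomial $G$, on either side, gives an element with leading monomial $S\cup G$.
\end{itemize}

\section{Approximation Ratio of Blow-ups}\label{sec:ratio}

Toss a fair coin repeatedly, and let $\tau_q$ be the number of tails before the $q$th head, with $\tau_0=0$.
For integers $p,q\ge0$, define
\[
    \varphi(p,q)=\Ex\bigl[\min(p,\tau_q)\bigr].
\]

\begin{theorem}\label{thm:ratio}
Over every field and for all $p,q\ge1$, we have
\[
    \inf_{A\ne O}\frac{\rho_A(p,q)}{\ncrank A}=\varphi(p,q).
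\]
Moreover, $\varphi(d,d)=d(1-\gamma_d)$, so~\eqref{eq:ratio} holds.
\end{theorem}

We prove the lower bound in Section~\ref{sec:lower} and its tightness in Section~\ref{sec:exterior}.

\subsection{A Recurrence for Rectangular Blow-ups}\label{sec:lower}

\begin{lemma}\label{lem:phi}
The following hold.
\begin{enumerate}
\item[\textup{(1)}] We have $\varphi(d,d)=d(1-\gamma_d)$ for $d\ge1$.
\item[\textup{(2)}] Let $g$ be a real function on $\{0,\dots,P\}\times\{0,\dots,Q\}$ that vanishes when $p=0$ or $q=0$.
If
\[
    2g(p,q)\ge g(p-1,q)+g(p,q-1)+\mu
\]
for all $p\in[P]$ and $q\in[Q]$, then $g\ge\mu\varphi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $\Pr[\tau_d=k]=\binom{d-1+k}{k}2^{-d-k}$.
Put $a_k=2k\Pr[\tau_d=k]$.
Then $a_{k+1}=(d+k)\Pr[\tau_d=k]$, and hence
\[
    d-\varphi(d,d)=\sum_{k=0}^{d-1}(d-k)\Pr[\tau_d=k]=\sum_{k=0}^{d-1}(a_{k+1}-a_k)=a_d=d\gamma_d .
\]

(2) The function $\varphi$ vanishes when $p=0$ or $q=0$.
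Conditioning on the first toss gives
$2\varphi(p,q)=\varphi(p-1,q)+\varphi(p,q-1)+1$ for $p,q\ge1$.
The claim follows by induction on $p+q$.
\end{proof}

Fix a set $R\subseteq\K\setminus\{0\}$ with $|R|\ge\max_i\rank A_i$.
We call a tuple $X$ of $q\times p$ matrices \emph{corner-optimal} if, for all $i\in[m]$ and $\lambda\in R$, adding $\lambda$ to the $(q,p)$ entry of $X_i$ does not increase $\rank A[X]$.
The next lemma extracts a dual solution from such a tuple.

\begin{lemma}\label{lem:corner}
Let $X$ be corner-optimal and $L=A[X]$.
Let $L^{\mathrm c}$ and $L^{\mathrm r}$ be obtained from $L$ by deleting the last block column and the last block row, respectively.
Then $U=\{v_p: v\in\ker L\}$ satisfies
\[
    \val_A(U)\le 2\rank L-\rank L^{\mathrm c}-\rank L^{\mathrm r}.
\]
\end{lemma}

\begin{proof}
Let $U'=\{f\in F:(0,\dots,0,f)\in\im L\}$.
Adding $\lambda$ to the $(q,p)$ entry of $X_i$ adds $\lambda N_i$ to $L$, where $N_iv=(0,\dots,0,A_iv_p)$.
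Lemma~\ref{lem:first-order} gives $N_i(\ker L)\le\im L$ for every $i$.
This says that $A(U)\le U'$.

The surjection $\ker L\to U$, $v\mapsto v_p$, has kernel $\ker L^{\mathrm c}\times\{0\}$.
Therefore
\[
    \dim E-\dim U=\rank L-\rank L^{\mathrm c}.
\]
The surjection $\im L\to\im L^{\mathrm r}$ that forgets the last component has kernel isomorphic to $U'$.
Therefore $\dim U'=\rank L-\rank L^{\mathrm r}$.
Adding these two equalities proves the lemma.
\end{proof}

\begin{corollary}\label{cor:pascal}
For all $p,q\ge1$, we have
\begin{equation}\label{eq:pascal}
    2\rho_A(p,q)\ge\rho_A(p-1,q)+\rho_A(p,q-1)+\ncrank A .
\end{equation}
Consequently, $\rho_A(p,q)\ge\varphi(p,q)\ncrank A$.
\end{corollary}

\begin{proof}
Choose $X$ so that $L$, $L^{\mathrm c}$, and $L^{\mathrm r}$ all have their maximum possible ranks.
Then $X$ is corner-optimal, and~\eqref{eq:pascal} follows from Lemma~\ref{lem:corner} and Theorem~\ref{thm:FR}.
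Now apply Lemma~\ref{lem:phi}(2).
\end{proof}

\subsection{Blow-ups of Exterior Multiplication}\label{sec:exterior}

Let $e_1,\dots,e_m$ be the standard basis of $\K^m$.
Let $C=\sum_i x_iC_i$, where $C_i\colon\Lambda\to\Lambda$ is left multiplication by $e_i$.
This is a $2^m\times2^m$ linear matrix with coefficients in the prime field.

\begin{lemma}\label{lem:exterior-nc}
We have $\ncrank C\ge2^m-\binom{m}{\lfloor m/2\rfloor}$.
\end{lemma}

\begin{proof}
The subsets of $[m]$ can be partitioned into $\binom{m}{\lfloor m/2\rfloor}$ chains in which consecutive sets differ by one element~\cite{dBTK}.
Let $U\le\Lambda$.
If $S$ is a leading monomial of $U$ and is not the top of its chain, then its successor $S\cup\{i\}$ is a leading monomial of $C(U)$.
Different sets have different successors, so $\dim C(U)\ge\dim U-\binom{m}{\lfloor m/2\rfloor}$.
Apply Theorem~\ref{thm:FR}.
\end{proof}

\begin{lemma}\label{lem:exterior-rank}
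If $m\ge pq$, then $\rho_C(p,q)\le2^m\varphi(p,q)$.
\end{lemma}

\begin{proof}
The $(a,b)$ block of $C[X]$ is left multiplication by $\theta_{ab}=\sum_i(X_i)_{ab}e_i$.
Choose $X$ so that $C[X]$ has maximum rank and the $pq$ vectors $\theta_{ab}$ are linearly independent.
Order them as $\theta_{11},\dots,\theta_{1p},\theta_{21},\dots,\theta_{qp}$, and extend this list to an ordered basis of $\K^m$.
We take leading monomials in this basis.

For $b\in[p]$, let $U_b\le\Lambda$ be the space of $b$th components of the vectors in $\ker C[X]$ whose last $p-b$ components vanish.
Then $\dim\ker C[X]=\sum_{b=1}^p\dim U_b$.
For $t\in\K^b$, put
\[
    \eta_a(t)=\sum_{c=1}^b t_c\theta_{ac},
    \qquad
    \omega(t)=\eta_1(t)\wedge\dots\wedge\eta_q(t).
\]
For every $w\in\Lambda$, the vector with components $t_c\,\omega(t)\wedge w$ for $c\le b$, and zero for $c>b$, belongs to $\ker C[X]$.
Indeed, the $a$th component of its image is $\eta_a(t)\wedge\omega(t)\wedge w=0$.
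Thus $t_b\,\omega(t)\wedge w\in U_b$ for all $t$.
Since $\K$ is infinite, $U_b$ contains $f\wedge w$ for every coefficient $f$ of the polynomial $\omega(t)$.

For $1\le c_1\le\dots\le c_q\le b$, the coefficient of $t_{c_1}\cdots t_{c_q}$ in $\omega(t)$ is the sum of $\theta_{1c'_1}\wedge\dots\wedge\theta_{qc'_q}$ over the distinct rearrangements $(c'_1,\dots,c'_q)$ of $(c_1,\dots,c_q)$.
Its leading monomial is $\{\theta_{1c_1},\dots,\theta_{qc_q}\}$.
We call such a set a \emph{staircase}.
It follows that every subset containing a staircase is a leading monomial of $U_b$.

To count these subsets, choose a subset $S$ of the basis uniformly at random, and walk from $(a,c)=(1,1)$.
If $\theta_{ac}\in S$, increase $a$; otherwise increase $c$.
Stop when $a>q$ or $c>b$.
No basis vector is inspected twice, so the inspections are independent fair coin tosses.
If the walk stops with $a>q$, then $S$ contains a staircase, and this happens with probability $\Pr[\tau_q<b]$.
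Hence
\[
    \dim\ker C[X]\ge2^m\sum_{b=1}^p\Pr[\tau_q<b]=2^m\bigl(p-\varphi(p,q)\bigr).
\]
The domain of $C[X]$ has dimension $2^mp$, so the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ratio}]
The infimum is at least $\varphi(p,q)$ by Corollary~\ref{cor:pascal}.
It is at most $\varphi(p,q)$ by Lemmas~\ref{lem:exterior-nc} and~\ref{lem:exterior-rank}, since $2^{-m}\binom{m}{\lfloor m/2\rfloor}\to0$ as $m\to\infty$.
The diagonal values are given by Lemma~\ref{lem:phi}(1).
\end{proof}

\begin{remark}
Replacing $A$ with $\left[\begin{smallmatrix}O&A\\-A^\top&O\end{smallmatrix}\right]$ doubles the nc-rank and the rank of every square blow-up.
Thus~\eqref{eq:ratio} is also the exact ratio for skew-symmetric linear matrices.
In particular, without the rank-two assumption of~\cite{OS}, the guarantee of the second-order blow-up is exactly $\frac58$.
\end{remark}

\section{Greedy Algorithm}\label{sec:greedy}

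In this section, $A$ is an $n\times n$ linear matrix with $n\ge2$, and $\K$ is any field with more than $n$ elements.
A smaller field can be replaced with an extension, in which case the certificates are defined over that extension.

\subsection{Algorithm Description}
For a tuple $X$ of $d\times d$ matrices, let $X^{p,q}$ be the tuple of their submatrices formed by the first $q$ rows and the first $p$ columns.
Algorithm~\ref{alg:greedy} visits the positions row by row and makes each $X^{p,q}$ corner-optimal.

\begin{algorithm}[htb]
\caption{Greedy algorithm for the nc-rank}\label{alg:greedy}
\begin{algorithmic}[1]
\Input $A_1,\dots,A_m\in\K^{n\times n}$, an order $d$, and $R\subseteq\K\setminus\{0\}$ with $|R|=n$.
\Output A tuple $X$ of $d\times d$ matrices and a subspace $U\le\K^n$.
\State $X_i\gets O$ for $i\in[m]$
\For{$q=1,\dots,d$}
  \For{$p=1,\dots,d$}
    \While{adding some $\lambda\in R$ to some $(X_i)_{qp}$ increases $\rank A[X^{p,q}]$}
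      \State $(X_i)_{qp}\gets(X_i)_{qp}+\lambda$
    \EndWhile
    \State $U_{p,q}\gets\{v_p:v\in\ker A[X^{p,q}]\}$
  \EndFor
\EndFor
\State \Return $X$ and a subspace $U$ that minimizes $\val_A$ among the $U_{p,q}$
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:greedy}
Algorithm~\ref{alg:greedy} performs $O(d^2mn^2)$ Gaussian eliminations on matrices of size polynomial in $d$, $m$, and $n$.
Its output satisfies
\begin{equation}\label{eq:greedy}
    (1-\gamma_d)\val_A(U)\le\tfrac1d\rank A[X]\le\ncrank A\le\val_A(U).
\end{equation}
For $d=n^2$, we have $\bigl\lceil\frac1d\rank A[X]\bigr\rceil=\ncrank A=\val_A(U)$.
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:greedy}}

Once position $(q,p)$ has been processed, $X^{p,q}$ is corner-optimal and none of its entries changes again.
Let $g(p,q)=\rank A[X^{p,q}]$ for the final tuple $X$.
Lemma~\ref{lem:corner} gives
\[
    2g(p,q)-g(p-1,q)-g(p,q-1)\ge\val_A(U_{p,q})\ge\val_A(U)
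\]
for $p,q\in[d]$.
The first inequality in~\eqref{eq:greedy} now follows from Lemma~\ref{lem:phi}.
The other two follow from~\eqref{eq:sandwich} and Theorem~\ref{thm:FR}.

Let $d=n^2$ and $r=\ncrank A$.
Then $(r+1)\gamma_d<(n+1)/(n\sqrt\pi)<1$.
If $\val_A(U)\ge r+1$, then~\eqref{eq:greedy} gives $r\ge(1-\gamma_d)(r+1)>r$, which is impossible.
So $\val_A(U)=r$, and $\frac1d\rank A[X]\ge(1-\gamma_d)r>r-1$.

Changing one $n\times n$ block changes the rank by at most $n$.
Hence each while loop makes at most $n$ updates, and each test of its condition tries at most $mn$ candidates.
This proves the bound on the number of eliminations. \qed

\medskip
Over $\Q$, we can take $R=[n]$.
All entries of $X$ then lie in $\{0,\dots,n^2\}$, so the algorithm has polynomial bit complexity.

\section{Blow-ups of Sublinear Order}\label{sec:sublinear}

Theorem~\ref{thm:ratio} does not help when the rank is already very close to the nc-rank.
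The following theorem covers that situation.

\begin{theorem}\label{thm:sublinear}
Let $A$ be a linear matrix with $r=\rank A<\ncrank A$.
For every integer $d\ge\bigl(\frac32(r+1)\bigr)^{2/3}$, we have $\rank\blowup{A}{d}\ge d(r+1)$.
\end{theorem}

By Theorem~\ref{thm:DM}(1) and~\eqref{eq:sandwich}, it suffices to prove that
\begin{equation}\label{eq:goal}
    \rank\blowup{A}{D}=Dr
    \quad\Longrightarrow\quad
    r+1>\tfrac23D^{3/2}.
\end{equation}
We fix $D\ge1$ satisfying the hypothesis of~\eqref{eq:goal}.
Section~\ref{sec:flag} builds a flag of length $D$ in a space of dimension $r+1$, and Section~\ref{sec:count} shows that its steps are large on average.

\subsection{The Flag Spanned by Generic Kernels}\label{sec:flag}

\begin{lemma}\label{lem:reduction}
There is an $(r+1)\times(r+1)$ submatrix $B$ of $A$ such that $\ncrank B=r+1$ and, for every $j\in[D]$, the minimum of $\dim\ker B[X]$ over tuples $X$ of $j\times j$ matrices is $j$.
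\end{lemma}

\begin{proof}
Take an $r\times r$ submatrix of rank $r$.
By~\eqref{eq:sandwich}, it is invertible over the free skew field.
Its Schur complement in $A$ over that skew field is nonzero because $\ncrank A>r$.
Adding the row and column of a nonzero entry gives a submatrix $B$ with $\ncrank B=r+1$ and $\rank B=r$.

Let $\nu(j)$ be the minimum in the statement.
We have $\nu(1)=1$, and $\nu(D)\ge D$ because $\rank\blowup{B}{D}\le\rank\blowup{A}{D}=Dr$.
Block diagonal substitutions show that $\nu$ is subadditive.
Thus $\nu(j)\le j$ and $D\le\nu(j)+(D-j)$ for $j\in[D]$.
\end{proof}

From now on, $E=\K^{r+1}$ is the domain of the coefficients $B_i$ of $B$.
For $j\in[D]$, let $\caO_j$ be the nonempty open set of tuples $X$ of $j\times j$ matrices with $\dim\ker B[X]=j$.
Define
\[
    T_j=\operatorname{span}\{v_a : X\in\caO_j,\ v\in\ker B[X],\ a\in[j]\}\le E,
    \qquad T_0=\{0\},
\]
and put
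\[
    k_j=\dim B(T_j)-\dim T_j .
\]
We have $k_0=0$.
Since $B$ has full nc-rank, Theorem~\ref{thm:FR} gives $k_j\ge0$ for all $j$.

The subspace $T_j$ is already determined by any nonempty open part of $\caO_j$.

\begin{lemma}\label{lem:hull}
Let $j\in[D]$ and $S\le E$.
If $\ker B[X]\le S^j$ for all $X$ in a nonempty open subset of $\caO_j$, then $T_j\le S$.
\end{lemma}

\begin{proof}
The condition $\dim(S^j\cap\ker B[X])\ge j$ says that the restriction of $B[X]$ to $S^j$ has rank at most $j\dim S-j$.
It is therefore Zariski closed.
As it holds on a nonempty open set, it holds for every $X$.
For $X\in\caO_j$, it means that $\ker B[X]\le S^j$.
\end{proof}

\begin{lemma}\label{lem:growth}
For $j\in[D]$, we have $T_{j-1}\le T_j$ and $\dim T_j-\dim T_{j-1}\ge k_{j-1}+1$.
\end{lemma}

\begin{proof}
Fix $z=(z_1,\dots,z_m)\in\caO_1$.
For $j=1$, the claim follows from $\ker B[z]\le T_1$.
Let $j\ge2$.
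Take any $X\in\caO_{j-1}$ and any tuple $y$ of $1\times(j-1)$ matrices, and put
\[
    \widetilde X_i=\begin{bmatrix}X_i&O\\y_i&z_i\end{bmatrix}
    \qquad(i\in[m]).
\]
For $v\in E^{j-1}$ and $w\in E$, we have
\[
    B[\widetilde X](v,w)=\bigl(B[X]v,\ B[y]v+B[z]w\bigr).
\]
The projection $(v,w)\mapsto v$ sends $\ker B[\widetilde X]$ into the $(j-1)$-dimensional space $\ker B[X]$.
The kernel of this projection is the one-dimensional space $\{0\}\times\ker B[z]$.
On the other hand, $\dim\ker B[\widetilde X]\ge j$ by Lemma~\ref{lem:reduction}.
Hence $\widetilde X\in\caO_j$, and the projection is onto.

Thus $\ker B[z]\le T_j$, and every $v\in\ker B[X]$ extends to a vector $(v,w)\in\ker B[\widetilde X]$.
All components of $(v,w)$ lie in $T_j$, so $T_{j-1}\le T_j$.

Now let $y$ have a single nonzero entry, equal to $1$, in the $a$th position of $y_i$.
Then $B_iv_a=B[y]v=-B[z]w\in B[z]T_j$.
Varying $X$, $v$, $a$, and $i$ while keeping $z$ fixed, we obtain $B(T_{j-1})\le B[z]T_j$.
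Since $T_j$ contains the one-dimensional kernel of $B[z]$,
\[
    \dim T_j=\dim B[z]T_j+1\ge\dim B(T_{j-1})+1=\dim T_{j-1}+k_{j-1}+1. \qedhere
\]
\end{proof}

A step of the flag is thus large when $k_{j-1}$ is large.
The next lemma shows that every step either decreases $k_j$ or is very large.

\begin{lemma}\label{lem:dichotomy}
For $j\in[D]$, we have $k_j\le k_{j-1}-1$ or $\dim T_j-\dim T_{j-1}\ge j+2$.
\end{lemma}

\begin{proof}
Put $G=T_j/T_{j-1}$, which is nonzero by Lemma~\ref{lem:growth}.
The maps $B_i$ induce the coefficients
\[
    H_i\colon G\to B(T_j)/B(T_{j-1})
\]
of a linear matrix $H$, and $H(G)$ is the whole target space.
Suppose that $\dim G\le j+1$.
Then $\ncrank H\le j+1$, so $\rank\blowup{H}{j}=j\ncrank H$ by Theorem~\ref{thm:DM}(2).

Let $\kappa=\dim G-\ncrank H$.
By Theorem~\ref{thm:FR}, $\kappa$ is the maximum of $\dim U-\dim H(U)$ over $U\le G$.
We claim that $G$ is the only maximizer.

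Let $U$ be any maximizer, and let $S\le T_j$ be its preimage.
Consider the nonempty open set of those $X\in\caO_j$ for which $\dim\ker H[X]=j\kappa$.
For such $X$, the map $H[X]$ sends $U^j$ into $H(U)^j$, so $U^j\cap\ker H[X]$ has dimension at least $j\kappa$.
It follows that $\ker H[X]\le U^j$.
Every $v\in\ker B[X]$ has its components in $T_j$, and its image in $G^j$ belongs to $\ker H[X]$.
Hence $\ker B[X]\le S^j$.
Lemma~\ref{lem:hull} gives $T_j\le S$, that is, $U=G$, as claimed.

In particular, the zero subspace is not a maximizer, so $\kappa\ge1$.
Finally,
\[
    \kappa=\dim G-\dim H(G)=k_{j-1}-k_j. \qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sublinear}}\label{sec:count}

Let $t_j=\dim T_j-\dim T_{j-1}$.
Call $j\in[D]$ a \emph{descent} if $k_j\le k_{j-1}-1$.
The index $1$ is not a descent, because $k_0=0\le k_1$.
We can therefore partition $[D]$ into intervals $\{a,\dots,b\}$ in which $a$ is not a descent and $a+1,\dots,b$ are descents.

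Consider one such interval, of length $\ell=b-a+1$.
Lemma~\ref{lem:dichotomy} gives $t_a\ge a+2$.
For $a<j\le b$, we have $k_{j-1}\ge k_b+(b-j+1)\ge b-j+1$, so Lemma~\ref{lem:growth} gives $t_j\ge b-j+2$.
Therefore
\[
    \sum_{j=a}^b t_j
    \ge a+2+\sum_{i=2}^{\ell}i
    =a+1+\frac{\ell(\ell+1)}2
    \ge\frac{b+\ell^2}{2}
    \ge\ell\sqrt b
    \ge\sum_{j=a}^b\sqrt j .
\]
Summing over the intervals, we obtain
\[
    r+1\ge\dim T_D\ge\sum_{j=1}^D\sqrt j>\frac23D^{3/2}.
\]
This proves~\eqref{eq:goal} and hence the theorem. \qed

\subsection{Identities of Matrix Algebras}

Let $\K$ be infinite.
An ABP is an acyclic directed graph with a source, a sink, and an affine form in $x_1,\dots,x_m$ on each arc.
It computes the sum, over all paths from the source to the sink, of the ordered products of the labels.
Its size is the number of vertices.

More generally, let $L=L_0+\sum_{i=1}^m x_iL_i$ with $L_i\in\K^{s\times s}$, and let $u,v\in\K^s$.
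We call $f=u^\top L^{-1}v$ a \emph{regular realization of size $s$} if $L$ is nonsingular at some point of $\K^m$.
For a tuple $X$ of $d\times d$ matrices, its value is
\[
    f(X)=(I_d\otimes u)^\top\Bigl(I_d\otimes L_0+\sum_{i=1}^m X_i\otimes L_i\Bigr)^{-1}(I_d\otimes v),
\]
whenever the inverse exists.
We say that $f$ is \emph{nonzero} if $f(X)\ne O$ for matrices $X$ of some dimension.
For a polynomial, this is equivalent to having a nonzero coefficient.
An ABP of size $s$ gives a regular realization of size $s$: take $L=I_s-N$, where $N$ is its labeled adjacency matrix, and let $u$ and $v$ be the unit vectors of the source and the sink.

\begin{corollary}\label{cor:abp}
If a nonzero regular realization $f$ of size $s$ vanishes on all tuples of $d\times d$ matrices at which it is defined, then
\[
    s>\tfrac23d^{3/2}-1 .
\]
In particular, this bound holds for every ABP computing a nonzero polynomial identity of $d\times d$ matrices.
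\end{corollary}

\begin{proof}
Introduce a new indeterminate $x_0$ and let
\[
    A=\begin{bmatrix}x_0L_0+\sum_{i=1}^m x_iL_i&x_0v\\x_0u^\top&0\end{bmatrix}.
\]
If $f$ is defined at a tuple $X$ of $e\times e$ matrices, taking the Schur complement gives
\begin{equation}\label{eq:schur}
    \rank A[(I_e,X)]=es+\rank f(X).
\end{equation}
Since $f$ is nonzero, \eqref{eq:sandwich} and~\eqref{eq:schur} imply $\ncrank A=s+1$.

For $d\times d$ matrices $X_0,\dots,X_m$ in a nonempty open set, $X_0$ is invertible and $f$ is defined at $X'=(X_0^{-1}X_i)_{i\in[m]}$.
Here we use that $L$ is nonsingular at a scalar point.
Multiplying on the left by $X_0^{-1}\otimes I_{s+1}$ and using~\eqref{eq:schur}, we get
\[
    \rank A[(X_0,\dots,X_m)]=ds+\rank f(X')=ds .
\]
Thus $\rank\blowup{A}{d}=ds$.
Regularity of the realization gives $\rank A\ge s$, so $\rank A=s$ by~\eqref{eq:sandwich}.
Theorem~\ref{thm:sublinear} now yields $d<\bigl(\frac32(s+1)\bigr)^{2/3}$.
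\end{proof}

A formula with inversions of size $s$ has a realization of size $O(s)$ whose matrix $L$ is invertible wherever the formula is defined~\cite{HW}.
Hence a nonzero formula that is defined at some scalar point, and in particular a nonzero division-free formula, does not vanish identically on matrices of dimension $O(s^{2/3})$.

\begin{remark}
The exponent $\frac32$ comes from the linear bound of Theorem~\ref{thm:DM}(2), used in Lemma~\ref{lem:dichotomy}.
If order $O(\sqrt n)$ attained the nc-rank of every $n\times n$ linear matrix, then every index $j$ that is not a descent would satisfy $t_j=\Omega(j^2)$.
The same count would then give an $\Omega(d^2)$ lower bound in Corollary~\ref{cor:abp}.
\end{remark}

\end{document}
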